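\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Non-Newtonian fluids: formation of singularities from smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Incompressible fluids whose stress derives from a convex potential have been studied since the work of Ladyzhenskaya, and the smoothness of their three-dimensional flows is a long-standing question. We answer it in the negative for general potentials: for every growth exponent $q\ge2$, there are a smooth uniformly convex potential and a smooth initial velocity for which the unforced flow ceases to be differentiable in finite time. In high dimension, we also construct a singular steady flow with a viscosity depending only on the norm of the strain rate.
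\end{abstract}

\begin{description}
\item[MSC 2020:] 35Q35, 76A05, 35B44, 35B65, 49N60.
\item[Keywords:] Non-Newtonian fluids, modified Navier-Stokes equations, singularities.
\end{description}

\section{Introduction}

Modifications of the Navier-Stokes equations in which the viscous stress is a monotone nonlinear function of the strain rate were proposed by O.~A.~Ladyzhenskaya \cite{La}. With periodic boundary conditions and no external force, the velocity $u$ and the pressure $p$ solve
\begin{align}
\partial_t u+\diver(u\otimes u)-\diver S(\D u)+\nabla p&=0,\quad \diver u=0 &&\text{in }(0,T)\times\T^3,\label{eq:ns}\\
u(0,\cdot)&=u_0&&\text{in }\T^3.\label{eq:ic}
\end{align}
Here $\T^3=\R^3/\mathbb Z^3$, and $\D u=(\nabla u+\nabla u^T)/2$ takes its values in the space $\Sy$ of traceless symmetric matrices. The stress is $S=\nabla F$, where the dissipative potential $F\in C^\infty(\Sy)$ satisfies, for some $q\ge 2$ and $c,C>0$,
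\begin{equation}\label{eq:F}
S(0)=0,\qquad c(1+|X|)^{q-2}|Y|^2\le D^2F(X)[Y,Y]\le C(1+|X|)^{q-2}|Y|^2 .
\end{equation}
Two levels of generality are usual:
\begin{itemize}
\item arbitrary potentials satisfying \eqref{eq:F}, as in \cite{MNRR,Se,FS};
\item shear dependent viscosities $S(X)=\nu(|X|)X$, the model being the power law
\begin{equation}\label{eq:power}
S(X)=(1+|X|^2)^{(q-2)/2}X.
\end{equation}
\end{itemize}
Slow steady flows are described by the generalized Stokes system
\begin{equation}\label{eq:stokes}
-\diver S(\D u)+\nabla p=0,\qquad \diver u=0,
\end{equation}
whose solutions minimize $\int F(\D u)$ among divergence free fields with the same boundary values.

For $q\ge5/2$, problem \eqref{eq:ns}--\eqref{eq:ic} has a unique global weak solution, see \cite{La,MNRR}. The problem of full regularity asks whether smooth data produce smooth solutions. The missing step is the continuity of $\nabla u$; we refer to \cite{MR} for a survey. Continuity of the gradient has been proved for plane flows, see \cite{KMS,FS,DKS} for the precise assumptions. In dimension three, the available theorems give partial regularity \cite{Se,FS}. To our knowledge, no singular solution of \eqref{eq:ns} or \eqref{eq:stokes} of the kind constructed below was known.

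For functionals of the full gradient with no divergence constraint, singular minimizers were found by Ne\v cas \cite{Ne} in high dimension, and by \v Sver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MS} in dimension three. Uhlenbeck's theorem \cite{Uh} excludes them when the integrand depends only on $|\nabla u|$, and whether that theorem extends to $|\D u|$ is a well known question. Note also that a singular steady state does not by itself show that a smooth flow becomes singular in finite time. The parabolic examples in \cite{SJ,Mo} concern systems whose coefficients depend on $(t,x)$ or on $u$.

In this paper we prove that full regularity fails:
\begin{itemize}
\item for every $q\ge2$ there is a potential satisfying \eqref{eq:F}, and obeying \eqref{eq:power} outside an arbitrarily small ball, for which \eqref{eq:stokes} has an explicit singular solution $\bar u$ in $\R^3$ (Theorem~\ref{th:steady});
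\item for this potential there are smooth data $u_0$, arbitrarily small in $H^2$, such that the solution of \eqref{eq:ns}--\eqref{eq:ic} develops the singularity $\bar u$ in finite time (Theorem~\ref{th:main}, the main result);
\item in dimension $d\ge 26$, system \eqref{eq:stokes} has a singular solution for a smooth shear dependent viscosity satisfying \eqref{eq:F}, so Uhlenbeck's theorem does not extend to this class (Theorem~\ref{th:iso}).
\end{itemize}
The three-dimensional potential has the symmetries of a tetrahedron but is not isotropic. Isotropic laws in dimension three, and the exact law \eqref{eq:power}, are not settled here.

Our starting point is the method by which Achdou, Camilli and Capuzzo-Dolcetta \cite{ACCD} prove the convergence of a scheme for mean field games, building on the uniqueness argument of Lasry and Lions \cite{LL}. Two objects are compared by regarding one of them as a solution of a perturbed system. An exact identity then bounds the sum of two weighted convexity gaps by the consistency errors, and no Lipschitz bound on the unknown solution is needed. For \eqref{eq:ns} this becomes a weighted relative energy identity. We apply it with a singular reference solution, and with the scale of observation in place of the mesh step; the consistency error is the convective term. The identity propagates closeness to $\bar u$ from one scale to the next, except in finitely many directions, which are removed by the choice of $u_0$.

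Selecting unstable directions by a topological argument is classical in blow-up problems, see \cite{BK,Ve,MZ} and, for an unspecified number of directions, \cite{MRRS}. Fitting a convex integrand to a prescribed solution follows \cite{SY,MS}. Weighted energy estimates for the Navier-Stokes equations appear in \cite{FL}, and the cancellations caused by polyhedral symmetry in \cite{Br}.

The steady flow is described in Section~\ref{sec:steady}. Section~\ref{sec:basic} contains the functional setting and the identity from which stability follows. The evolution problem is treated in Section~\ref{sec:evol}, and shear dependent viscosities in Section~\ref{sec:iso}. Technical proofs are collected in Appendix~\ref{app}.

\section{A singular steady flow}\label{sec:steady}

\paragraph{Symmetries}
Let $\cO$ be the group of the $24$ signed permutation matrices of size $3$ with an even number of minus signs. A function $p$, a vector field $v$ or a matrix field $\sigma$ is called \emph{equivariant} if, for all $R\in\cO$,
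\[
p(Rx)=p(x),\qquad v(Rx)=Rv(x),\qquad \sigma(Rx)=R\sigma(x)R^T .
\]
No nonzero vector is fixed by $\cO$, and only multiples of the identity commute with $\cO$. Hence an equivariant harmonic polynomial of degree at most two is constant. We call $F$ \emph{invariant} if $F(RXR^T)=F(X)$ for $R\in\cO$; this forces $S(0)=0$.

\paragraph{Velocity and stress}
Let $h(x)=x_1x_2x_3$ and
\[
U(x)=\frac{\nabla h(x)}{|x|}+\frac{h(x)\,x}{|x|^3}.
\]
This field is equivariant, Lipschitz and positively homogeneous of degree one. It is even and nonzero, hence not linear. For $\theta$ in the unit sphere, define two elements of $\Sy$:
\[
E(\theta)=D^2h(\theta)+h(\theta)(I-3\theta\otimes\theta),\qquad
\Sigma(\theta)=D^2h(\theta)-h(\theta)(I-3\theta\otimes\theta).
\]
Differentiation gives $\D U=E(x/|x|)$, so $\diver U=0$. Since $h$ is a harmonic cubic,
\[
\diver\frac{D^2h}{|x|}=-\frac{2\nabla h}{|x|^3},\qquad
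\diver\frac{h\,x\otimes x}{|x|^5}=\frac{2hx}{|x|^5},\qquad
\nabla\frac{h}{|x|^3}=\frac{\nabla h}{|x|^3}-\frac{3hx}{|x|^5},
\]
and therefore
\begin{equation}\label{eq:balance}
\diver\Sigma(x/|x|)=-3\nabla\bigl(h/|x|^3\bigr)\qquad\text{for }x\neq0 .
\end{equation}

\paragraph{Dissipative potential}
The next two lemmas, proved in Appendix~\ref{app}, show that $\Sigma$ is the stress produced by $E$ for a convex potential.

\begin{lemma}\label{lem:gap}
Let $f=-15h^2$. There is $c>0$ such that, for all unit vectors $\theta,\theta'$,
\begin{equation}\label{eq:gap}
f(\theta')-f(\theta)-\Sigma(\theta):\bigl(E(\theta')-E(\theta)\bigr)\ge c|\theta'-\theta|^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:ext}
Let $q\ge2$ and $\delta>0$. There are $\lambda>0$ and an invariant $F\in C^\infty(\Sy)$ satisfying \eqref{eq:F}, such that \eqref{eq:power} holds for $|X|\ge\delta$ and $S(\lambda E(\theta))=\lambda\Sigma(\theta)$ for all unit vectors $\theta$.
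\end{lemma}

\paragraph{Conclusion}
The fields differentiated in \eqref{eq:balance} are bounded, so \eqref{eq:balance} holds in the sense of distributions in $\R^3$. We have obtained:

\begin{theorem}\label{th:steady}
With $F$ and $\lambda$ as in Lemma~\ref{lem:ext}, the pair $\bar u=\lambda U$, $\bar p=-3\lambda h/|x|^3$ is a weak solution of \eqref{eq:stokes} in $\R^3$. The field $\bar u$ is smooth away from the origin and is not differentiable at the origin.
\end{theorem}

\section{Basic facts on flows close to $\bar u$}\label{sec:basic}

In this section and the next, $F$ and $\bar u$ are those of Theorem~\ref{th:steady}, and $q'=q/(q-1)$. If $T=\ell^{-2}$, replacing $u$ by $\ell u(T+t/\ell^2,x/\ell)$ turns \eqref{eq:ns} into
\begin{equation}\label{eq:nsl}
\partial_tu+\ell^{-2}\diver(u\otimes u)-\diver S(\D u)+\nabla p=0,\quad\diver u=0\qquad\text{in }(-1,0)\times\R^3,
\end{equation}
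with $u$ and $p$ of period $\ell$ in each space variable. A solution of \eqref{eq:ns} or \eqref{eq:nsl} is called \emph{strong} if, on a period cell,
\[
u\in L^\infty_t(H^2\cap W^{1,q}),\qquad \partial_tu\in L^\infty_tL^2,\qquad p\in L^\infty_tL^{q'} .
\]
Strong solutions are bounded and continuous, and smooth solutions are strong.

\subsection{Preliminary lemmas}

Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $w=\langle x\rangle^{-6}$. We write $\|\cdot\|_s$ for the norm of $L^s_w=L^s(\R^3,w\,dx)$, and $\|\cdot\|=\|\cdot\|_2$. Let $\cX$ be the Hilbert space of equivariant divergence free fields in $L^2_w$, and $\cD=\cX\cap C_c^\infty$. The weight is chosen so that $\bar u\in\cX$, and so that the dilation $Z_\rho v(x)=\rho^{-1}v(\rho x)$, $0<\rho<1$, contracts the far field:
\begin{equation}\label{eq:far}
\int_{|x|>1/\rho}|Z_\rho v|^2w\,dx=\int_{|y|>1}\frac{\rho\,|v|^2}{(\rho^2+|y|^2)^3}\,dy\le 8\rho\|v\|^2 .
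\end{equation}
We also set
\[
\cM(v)=\sup_{R\ge1}R^{-5}\int_{B_R}|v|^2 .
\]
The following three lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:pressure}
There is a linear operator $\Pi$ from equivariant matrix fields to equivariant functions such that $\Delta\Pi\sigma=\diver\diver\sigma$ and $\|\Pi\sigma\|_s\le C_s\|\sigma\|_s$ for every $1<s<\infty$. Any equivariant solution $\pi\in L^s_w$ of $\Delta\pi=\diver\diver\sigma$ differs from $\Pi\sigma$ by a constant.
\end{lemma}

\begin{lemma}\label{lem:interp}
The space $\cD$ is dense in $\cX$. For all $\eta,M>0$ and all fields $v$ with $\cM(v)\le M$,
\[
\|v/\langle x\rangle\|_q^q\le\eta\|\D v\|_q^q+C_{\eta,M}\|v\|^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:strong}
Let $\mathcal C$ be a bounded subset of a finite dimensional subspace of $\cD$, whose elements satisfy $|\nabla u_0|\le C_0$. For $\ell$ large and $u_0\in\mathcal C$, system \eqref{eq:nsl} has a unique strong solution equal at $t=-1$ to the $\ell$-periodic extension of $u_0$. It is equivariant, it is bounded independently of $\ell$ and $u_0$, and it depends continuously on $u_0$ in $C([-1,0];\cX)$. Moreover
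\begin{equation}\label{eq:ut}
\|\partial_tu(t)\|_{L^2(\mathrm{cell})}\le C\bigl(1+\|\nabla^2u_0\|_{L^2(\R^3)}\bigr),
\end{equation}
where $C$ depends only on $F$ and $C_0$.
\end{lemma}

\subsection{The convexity gap $\cG(m,u,\tilde u)$}

As in \cite{ACCD}, for a nonnegative weight $m$ we consider
\[
\cG(m,u,\tilde u)=\int_{\R^3}m\,\bigl(F(\D\tilde u)-F(\D u)-S(\D u):(\D\tilde u-\D u)\bigr)\,dx\ \ge0 .
\]
Given $u$, we shall always write
\[
v=u-\bar u,\qquad \sigma=S(\D u)-S(\D\bar u),\qquad e=\sigma:\D v,\qquad A(x)=D^2F(\D\bar u(x)).
\]
Then $\cG(m,u,\bar u)+\cG(m,\bar u,u)=\int me$. Split $\sigma=\sigma_1+\sigma_2$, with $\sigma_1=\sigma 1_{\{|\D v|\le1\}}$. Since $\D\bar u$ is bounded, \eqref{eq:F} and Taylor's formula give
\begin{equation}\label{eq:coercive}
|\D v|^2+|\D v|^q+|\sigma_1|^2+|\sigma_2|^{q'}+|\sigma-A\D v|\le Ce .
\end{equation}
Thus the gaps control both the distance to $\bar u$ and the error made in linearizing at $\bar u$.

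\subsection{The stability identity}\label{sec:identity}

Let $u$ be an equivariant strong solution of \eqref{eq:nsl}. We regard it as a solution of the system without convection, which $\bar u$ solves exactly, with the consistency error $a=-\ell^{-2}u\otimes u$. By Lemma~\ref{lem:pressure} with $s=q'$,
\begin{equation}\label{eq:diff}
\partial_tv=\diver(\sigma+a-\pi I),\qquad \pi=\Pi(\sigma+a).
\end{equation}
Let $m\ge0$ be smooth, with $m+\langle x\rangle|\nabla m|\le Cw$. Testing \eqref{eq:diff} with $mv$ gives
\begin{equation}\label{eq:identity}
\frac12\frac{d}{dt}\int m|v|^2+\cG(m,u,\bar u)+\cG(m,\bar u,u)
=-\int m\,a:\D v-\int(\sigma+a-\pi I):(v\otimes\nabla m).
\end{equation}
Set $\mathcal E=\int we$. By \eqref{eq:coercive} and Lemma~\ref{lem:pressure}, used with $s=2$ for $\sigma_1+a$ and with $s=q'$ for $\sigma_2$, the right side of \eqref{eq:identity} is at most
\[
C\Bigl(\|a\|\,\mathcal E^{1/2}+(\mathcal E^{1/2}+\|a\|)\|v\|+\mathcal E^{1/q'}\|v/\langle x\rangle\|_q\Bigr).
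\]
If $\cM(v(t))\le M$, Young's inequality and Lemma~\ref{lem:interp} bound this, for every $\eta>0$, by
\begin{equation}\label{eq:rhs}
\eta\,\mathcal E+C_{\eta,M,m}\bigl(\|v\|^2+\|a\|^2\bigr).
\end{equation}
No pointwise bound on $\nabla u$ has been used.

\section{Study of the evolution problem in dimension three}\label{sec:evol}

\paragraph{Standing notation (in Section~\ref{sec:evol})}
\begin{itemize}
\item We fix a smooth function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\varepsilon<1/2$ we set
\[
\bar u^\varepsilon=\tfrac13\curl\Bigl(\bigl(\chi(\varepsilon^3|x|)-\chi(|x|/\varepsilon)\bigr)\,\bar u\times x\Bigr)\in\cD .
\]
By homogeneity $\curl(\bar u\times x)=3\bar u$, and
\begin{equation}\label{eq:trunc}
\|\bar u^\varepsilon-\bar u\|^2\le C\varepsilon^3,\qquad\|\nabla^2\bar u^\varepsilon\|_{L^2(\R^3)}^2\le C\varepsilon^{-3}.
\end{equation}
\item We fix $C_0$ such that $|\nabla\bar u|$ and $|\nabla\bar u^\varepsilon|$ are at most $C_0-1$ for all $\varepsilon$, and we set $M=22C_0^2+2$.
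\item An equivariant strong solution $u$ of \eqref{eq:nsl}, for some $\ell$, is called \emph{$\varepsilon$-admissible} if
\begin{equation}\label{eq:adm}
\|v(-1)\|\le\varepsilon,\qquad \ell^{-2}\|u\|_{L^\infty}\le\varepsilon^2,\qquad\sup_{-1\le t\le0}\cM(v(t))\le M .
\end{equation}
\end{itemize}

\subsection{A priori estimates}

If $u$ is $\varepsilon$-admissible, then $\|a\|\le\varepsilon^2(\|v\|+\|\bar u\|)$. Identity \eqref{eq:identity} with $m=w$, the bound \eqref{eq:rhs} and Gronwall's lemma give
\begin{equation}\label{eq:stab}
\sup_{-1\le t\le0}\|v(t)\|^2+\int_{-1}^0\!\int we\le K^2\varepsilon^2,
\end{equation}
with $K\ge1$ independent of $\varepsilon$, $\ell$ and $u$. If the last condition in \eqref{eq:adm} is only known on $[-1,t_*]$, then \eqref{eq:stab} holds on that interval. Taking now $0\le m\in C_c^\infty$ in \eqref{eq:identity}, we get, for $t<t_1$ and every $\eta>0$,
\begin{equation}\label{eq:local}
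\int m|v(t_1)|^2\le\int m|v(t)|^2+\bigl(\eta+C_{\eta,m}(t_1-t)\bigr)\varepsilon^2 .
\end{equation}

\subsection{The linearized problem}

Consider the system
\begin{equation}\label{eq:lin}
\partial_t\varphi=\diver\bigl(A\D\varphi-\Pi(A\D\varphi)I\bigr),\qquad\varphi(-1)=\varphi_0\in\cX,
\end{equation}
in the class $\varphi\in L^\infty(-1,0;\cX)$, $\D\varphi\in L^2(-1,0;L^2_w)$. By Korn's inequality, $w^{1/2}\varphi\in L^2_tH^1(\R^3)$, and its time derivative lies in $L^2_tH^{-1}(\R^3)$. Hence $\varphi\in C([-1,0];\cX)$, and the computation of \S~\ref{sec:identity} applies with $\sigma=\sigma_1=A\D\varphi$ and $a=0$. No bound on $\cM(\varphi)$ is needed, because $\sigma_2=0$. After increasing $K$, estimates \eqref{eq:stab} and \eqref{eq:local} hold for $\varphi$, with $\|\varphi_0\|$ in place of $\varepsilon$.

This proves uniqueness for \eqref{eq:lin}. For $\varphi_0\in\cD$, the usual finite energy solution of the linear Stokes system with coefficients $A$ is equivariant, and solves \eqref{eq:lin} by Lemma~\ref{lem:pressure}. Existence for all $\varphi_0\in\cX$ follows by density. We can therefore define bounded operators on $\cX$ by
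\[
\cT_\rho\varphi_0=Z_\rho\,\varphi(-\rho^2),\qquad0<\rho<1 .
\]
Since $A$ is homogeneous of degree zero, uniqueness gives $\cT_\rho\cT_{\rho'}=\cT_{\rho\rho'}$.

\begin{lemma}\label{lem:compact}
Let $\varepsilon_k\to0$, let $u_k$ be $\varepsilon_k$-admissible, and set $\varphi_k=v_k/\varepsilon_k$. Assume that $\varphi_k(-1)\rightharpoonup\varphi_0$ in $\cX$, and let $\varphi$ solve \eqref{eq:lin}. For every $t_1\in(-1,0]$, $\varphi_k(t_1)$ converges to $\varphi(t_1)$ weakly in $\cX$ and strongly in $L^2_{\rm loc}$. The same holds if the $\varphi_k$ are solutions of \eqref{eq:lin} whose data converge weakly to $\varphi_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive} and \eqref{eq:stab}, the sequences $\varphi_k$, $\D\varphi_k$ and $\sigma_k/\varepsilon_k$ are bounded in $L^\infty_t\cX$, $L^2_tL^2_w$ and $L^{q'}_tL^{q'}_w$ respectively. Moreover,
\[
\sigma_k/\varepsilon_k-A\D\varphi_k\to0\ \text{ in }L^1_tL^1_w,\qquad a_k/\varepsilon_k\to0\ \text{ in }L^\infty_tL^2_w .
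\]
By \eqref{eq:diff}, $\partial_t\varphi_k$ is bounded in $L^{q'}_tW^{-1,q'}(B_R)$ for every $R$. We use Korn's inequality, the Aubin-Lions lemma and equicontinuity in $W^{-1,q'}(B_R)$. Along a subsequence, $\varphi_k$ converges strongly in $L^2_tL^2_{\rm loc}$, and weakly in $\cX$ at every time. Since $\Pi$ is bounded on $L^{q'}_w$, we can pass to the limit in \eqref{eq:diff}. The limit solves \eqref{eq:lin}, so it is $\varphi$, and the whole sequence converges.

Average \eqref{eq:local} over $t\in(t_1-\delta,t_1)$ and let $k\to\infty$:
\[
\limsup_k\int m|\varphi_k(t_1)|^2\le\frac1\delta\int_{t_1-\delta}^{t_1}\int m|\varphi|^2+\eta+C_{\eta,m}\delta .
\]
As $\delta\to0$ and then $\eta\to0$, the right side tends to $\int m|\varphi(t_1)|^2$. Together with weak convergence, this gives strong local convergence. The same argument applies to solutions of \eqref{eq:lin}, with no linearization error.
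\end{proof}

\begin{lemma}\label{lem:step}
There are $\rho,\tau\in(0,1)$ with $\rho\le\tau^2$, a bounded projection $P$ of $\cX$ onto a finite dimensional subspace $\cX_u$, and an isomorphism $\Lambda$ of $\cX_u$ with $\|\Lambda^{-1}\|\le1/(2\tau)$, having the following property. For every $\eta>0$, if $\varepsilon$ is small enough and $u$ is $\varepsilon$-admissible, then $v^+=Z_\rho v(-\rho^2)$ satisfies
\begin{equation}\label{eq:step}
\|Pv^+-\Lambda Pv(-1)\|\le\eta\varepsilon,\qquad\|v^+\|\le\frac\tau2\,\varepsilon+\|\Lambda\|\,\|Pv(-1)\| .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho_0$ with $K\sqrt{8\rho_0}\le1/4$. As maps from $\cX$ to $L^2_w$, the operator $1_{\{|x|\le1/\rho_0\}}\cT_{\rho_0}$ is compact by Lemma~\ref{lem:compact}, and $1_{\{|x|>1/\rho_0\}}\cT_{\rho_0}$ has norm at most $1/4$ by \eqref{eq:far}. Composing with the orthogonal projection onto $\cX$, we see that the essential spectral radius of $\cT_{\rho_0}$ is at most $1/4$.

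Choose $\vartheta\in(1/4,1)$ which is not the modulus of a point of the complex spectrum. Let $P$ be the spectral projection associated with the points of modulus larger than $\vartheta$. It is real, and its range $\cX_u$ has finite dimension. For an integer $J$, set $\rho=\rho_0^J$, $\tau=\vartheta^J$ and $\Lambda=\cT_\rho|_{\cX_u}$. We have $K\sqrt{8\rho}\le4^{-J}$, hence $\rho\le\tau^2$. By the spectral radius formula, we can fix $J$ so that
\[
\|\Lambda^{-1}\|\le\frac1{2\tau},\qquad\|\cT_\rho(I-P)\|+K\sqrt{8\rho}\le\frac\tau4 .
\]

Suppose that \eqref{eq:step} fails for some $\eta$ along a sequence $\varepsilon_k\to0$. We may assume that $v_k(-1)/\varepsilon_k\rightharpoonup\varphi_0$, with $\|\varphi_0\|\le1$. By Lemma~\ref{lem:compact}, $v_k^+/\varepsilon_k$ converges to $\cT_\rho\varphi_0$ weakly in $\cX$ and strongly in $L^2_{\rm loc}$. Since $P$ has finite rank, $Pv_k^+/\varepsilon_k$ and $\Lambda Pv_k(-1)/\varepsilon_k$ have the same limit $\Lambda P\varphi_0$. By \eqref{eq:far} and \eqref{eq:stab},
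\[
\limsup_k\|v_k^+\|/\varepsilon_k\le\|\cT_\rho\varphi_0\|+K\sqrt{8\rho}\le\frac\tau4+\|\Lambda\|\,\|P\varphi_0\| .
\]
Thus \eqref{eq:step} holds for large $k$, a contradiction.
\end{proof}

\subsection{Formation of the singularity}

\begin{theorem}\label{th:main}
Let $q\ge2$ and $\delta>0$, and let $F$ and $\bar u$ be as in Theorem~\ref{th:steady}. There are $C,\gamma>0$ with the following property. For every small enough $T>0$, there is a divergence free $u_0\in C^\infty(\T^3)$, with $\|u_0\|_{H^2}\le CT^{1/4}$, such that \eqref{eq:ns}--\eqref{eq:ic} has a unique strong solution $u$ on $[0,T]$, and
\begin{equation}\label{eq:profile}
\sup_{T-r^2\le t\le T}\ r^{-5}\int_{B_r}|u(t,x)-\bar u(x)|^2dx\le C\bigl(r/\sqrt T\bigr)^\gamma,\qquad0<r\le\sqrt T .
\end{equation}
In particular, $u(T,\cdot)$ is not differentiable at the origin, and \eqref{eq:ns}--\eqref{eq:ic} has no smooth solution on $[0,T]\times\T^3$.
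\end{theorem}

\begin{proof}
We work with \eqref{eq:nsl}. Since $\cD$ is dense and $\cX_u$ has finite dimension, $P(\cD)=\cX_u$. So there is a linear map $\Psi:\cX_u\to\cD$ with $P\Psi y=y$. Fix $b>0$ such that $\|\Psi y\|\le1/2$ on $Y=\{y\in\cX_u:\|y\|\le b\}$. Then fix $\eta>0$ such that
\begin{equation}\label{eq:eta}
\eta\le b\tau/2,\qquad\|\Lambda\|\eta\le\tau^2/2 .
\end{equation}
Below, $\varepsilon$ is a fixed small number, and $\ell$ is any number which is large enough in terms of $\varepsilon$.

\paragraph{Step 1: a family of admissible solutions}
For $y\in Y$, let $u^y$ be the solution given by Lemma~\ref{lem:strong} for the datum $\bar u^\varepsilon+\varepsilon\Psi y$. For small $\varepsilon$, the gradient of this datum is bounded by $C_0$. The norm in $L^2_w$ of the sum of its nontrivial periodic translates tends to zero as $\ell\to\infty$. Hence \eqref{eq:trunc} and Lemma~\ref{lem:strong} give, for all $y\in Y$,
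\begin{equation}\label{eq:start}
\|v^y(-1)\|\le\varepsilon,\qquad\|Pv^y(-1)-\varepsilon y\|\le b\varepsilon/2,\qquad\ell^{-2}\|u^y\|_{L^\infty}\le\varepsilon^2 .
\end{equation}
It remains to bound $\cM(v^y(t))$. Since $|v^y(-1,x)|\le2C_0|x|$, we have $\cM(v^y(-1))\le11C_0^2$. If $R\ge1/\varepsilon$ and $\ell\ge1/\varepsilon$, then \eqref{eq:ut} and \eqref{eq:trunc} yield, for all $t$,
\[
R^{-5}\int_{B_R}|v^y(t)|^2\le22C_0^2+CR^{-5}(1+R/\ell)^3\varepsilon^{-3}\le22C_0^2+C\varepsilon^2\le M .
\]
If $1\le R\le1/\varepsilon$, then, as long as $\cM(v^y)\le M$, estimate \eqref{eq:stab} gives
\[
R^{-5}\int_{B_R}|v^y(t)|^2\le8R\|v^y(t)\|^2\le8K^2\varepsilon\le1 .
\]
By continuity in time, $\cM(v^y(t))\le M$ on $[-1,0]$. Thus every $u^y$ is $\varepsilon$-admissible.

\paragraph{Step 2: choice of the datum}
Let $u_j(t,x)=\rho^{-j}u^y(\rho^{2j}t,\rho^jx)$. This is a strong solution of \eqref{eq:nsl} with $\ell$ replaced by $\ell_j=\rho^{-j}\ell$. Set
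\[
v_j=u_j-\bar u,\qquad y_j=Pv_j(-1),\qquad d_j=y_{j+1}-\Lambda y_j ,
\]
and let $\tilde d_j$ be the projection of $d_j$ onto the closed ball of $\cX_u$ with center $0$ and radius $\eta\varepsilon\tau^j$. These vectors depend continuously on $y$. Define
\[
\Theta(y)=y-\frac1\varepsilon\Bigl(y_0+\sum_{j\ge0}\Lambda^{-j-1}\tilde d_j\Bigr).
\]
The series converges uniformly, and its norm is at most $\eta\varepsilon\sum_j(2\tau)^{-j-1}\tau^j=\eta\varepsilon/\tau$. By \eqref{eq:eta} and \eqref{eq:start}, $\Theta$ maps $Y$ continuously into itself. Brouwer's theorem provides $y\in Y$, fixed from now on, such that
\begin{equation}\label{eq:fixed}
y_0=-\sum_{j\ge0}\Lambda^{-j-1}\tilde d_j .
\end{equation}

\paragraph{Step 3: passage through all scales}
We claim that $u_j$ is $\varepsilon\tau^j$-admissible for every $j$. This holds for $j=0$. Assume it up to the index $j$. The first inequality in \eqref{eq:step} gives $\tilde d_i=d_i$ for $i\le j$. Hence, by \eqref{eq:fixed},
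\[
y_j=\Lambda^jy_0+\sum_{i<j}\Lambda^{j-1-i}d_i=-\sum_{i\ge j}\Lambda^{j-1-i}\tilde d_i,\qquad\|y_j\|\le\eta\varepsilon\tau^{j-1}.
\]
The second inequality in \eqref{eq:step} and \eqref{eq:eta} now give $\|v_{j+1}(-1)\|\le\varepsilon\tau^{j+1}$. Next,
\[
\ell_{j+1}^{-2}\|u_{j+1}\|_{L^\infty}\le\rho^{j+1}\varepsilon^2\le(\varepsilon\tau^{j+1})^2 .
\]
Finally,
\[
R^{-5}\int_{B_R}|v_{j+1}(t)|^2=(\rho R)^{-5}\int_{B_{\rho R}}|v_j(\rho^2t)|^2 .
\]
If $\rho R\ge1$, this is at most $M$. If $1\le R<1/\rho$, it is at most $8\rho^{-5}K^2\varepsilon^2\le M$, by \eqref{eq:stab}. The claim follows.

\paragraph{Step 4: conclusion}
Define $\gamma>0$ by $\rho^\gamma=\tau^2$. For $\rho^{j+1}<r\le\rho^j$ and $-r^2\le t\le0$, estimate \eqref{eq:stab} for $u_j$ gives
\[
\int_{B_r}|u^y(t)-\bar u|^2\le8K^2\varepsilon^2\rho^{5j}\tau^{2j}\le Cr^{5+\gamma}.
\]
In the original variables, with $T=\ell^{-2}$, this is \eqref{eq:profile}. The datum $u_0(x)=\ell^{-1}u^y(-1,\ell x)$ satisfies $\|u_0\|_{H^2(\T^3)}\le C\ell^{-1/2}$. If $u(T,\cdot)$ were differentiable at the origin, \eqref{eq:profile} would force $\bar u$ to be linear, which it is not.
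\end{proof}

\begin{remark}
We do not claim that $T$ is the first singular time. The singularity is produced by the viscous term, and convection only enters as a small error. The result therefore has no bearing on the classical Navier-Stokes equations.
\end{remark}

\section{Study of shear dependent viscosities in high dimension}\label{sec:iso}

This section is independent of the previous ones.

\begin{theorem}\label{th:iso}
Let $d\ge26$. There is a smooth function $\nu>0$ on $[0,\infty)$, equal to $1$ near $0$ and near infinity and satisfying $(r\nu(r))'>0$, such that \eqref{eq:stokes} with $S(X)=\nu(|X|)X$ has a Lipschitz weak solution in $\R^d$ which is not $C^1$.
\end{theorem}

\begin{proof}
It suffices to treat $d=26$, since one can add dummy variables and zero components. Let $n=4$, $k=22$ and $x=(x',x'')\in\R^n\times\R^k$. The dimensions are chosen so that
\begin{equation}\label{eq:dim}
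d(d+2)=728>704=8nk .
\end{equation}
We identify $O(n)\times O(k)$-invariant functions on the unit sphere with functions of $z=|x'|^2/|x|^2\in[0,1]$, and we set
\[
s=z(1-z),\qquad\partial=2s\frac{\mathrm d}{\mathrm dz},\qquad b_0=zd-n,\qquad\beta=4z-2-b_0 .
\]
The spherical operators satisfy
\begin{equation}\label{eq:sphere}
s\Delta_S=\partial^2+\beta\partial,\qquad\nabla_Sb_0\cdot\nabla_S=2d\,\partial,\qquad(\Delta_S+2d)b_0=0 .
\end{equation}

\paragraph{Step 1: reduction to a scalar equation}
For a smooth function $W(z)$, let
\[
u=(Ux',Vx''),\qquad U=(k-\partial)W,\qquad V=-(n+\partial)W .
\]
Then $\diver u=(n+\partial)U+(k-\partial)V=0$, and $x\cdot u=|x|^2b$ with $b=b_0W-\partial W$. Conversely, every smooth $b$ with zero mean on the sphere is obtained in this way, from
\[
W(z)=-\frac1{2z^{n/2}(1-z)^{k/2}}\int_0^z\zeta^{n/2-1}(1-\zeta)^{k/2-1}b(\zeta)\,\mathrm d\zeta ,
\]
and the map $b\mapsto W$ is continuous in each $C^j([0,1])$. We also have
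\begin{equation}\label{eq:norm}
|\D u|^2=(n-1)U^2+(k-1)V^2+(U+\partial U)^2+(V-\partial V)^2+2s\bigl((1-z)V_z-zU_z\bigr)^2 .
\end{equation}
By homogeneity, $2(\D u)x=\nabla(x\cdot u)$. Since $\D u$ is traceless, for any smooth $\mu(z)$,
\begin{equation}\label{eq:radial}
2x\cdot\diver(\mu\D u)=\diver_S(\mu\nabla_Sb)+2d\mu b .
\end{equation}
By symmetry and homogeneity, the tangential part of $\diver(\mu\D u)$ is the gradient of a smooth function of $z$. Hence, if the right side of \eqref{eq:radial} is constant, then $\diver(\mu\D u)=\nabla p$ for $x\ne0$, where $p$ is a multiple of $\log|x|$ plus a bounded function. This equation then holds across the origin in the sense of distributions. We look for such a pair $(W,\mu)$ for which $|\D u|$ and $\mu|\D u|$ have positive derivatives with respect to $z$ on $[0,1]$.

\paragraph{Step 2: the first order problem}
The pair $W=\mu=1$ gives a linear flow. Take $W=1+\delta W_1$ and $\mu=1+\delta g$, and put $\psi=\partial W_1$ and $b_1=b_0W_1-\psi$. By \eqref{eq:norm},
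\[
|\D u|=\sqrt{nkd}\,\bigl(1+\delta f+O(\delta^2)\bigr),\qquad f=\frac{(n+\partial)(k-\partial)W_1}{nk}.
\]
The right side of \eqref{eq:radial} equals $\delta c+O(\delta^2)$ provided that $(\Delta_S+2d)b_1+2d\,\partial g=c$. By \eqref{eq:sphere}, $s(\Delta_S+2d)b_1=-\cB\psi$, where
\[
\cB\psi=\partial^2\psi+(\beta-b_0)\partial\psi-(b_0\beta+2sd)\psi .
\]
We are thus led to
\begin{equation}\label{eq:fg}
f_z=\frac{(n+\partial)(k-\partial)\psi}{2nks},\qquad g_z=\frac{cs+\cB\psi}{4s^2d}.
\end{equation}
We shall find a polynomial $\psi$ divisible by $s$, and a constant $c$, such that $f_z$ and $f_z+g_z$ are polynomials which are positive on $[0,1]$. Note that if $\partial\psi=\kappa\psi$, then
\[
(n+\partial)(k-\partial)\psi=\bigl((n+\kappa)(k-\kappa)-\partial\kappa\bigr)\psi,\qquad
\cB\psi=\bigl((\kappa+\beta)(\kappa-b_0)+\partial\kappa-2sd\bigr)\psi .
\]

First take $\psi_0=z^{k/2}(1-z)^{n/2}$, which is divisible by $s^2$, and $c_0=0$. Here $\kappa=k-zd$, and \eqref{eq:fg} gives
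\[
f_z=\frac{d(d+2)}{2nk}\psi_0,\qquad g_z=\frac{(d-2)(1-4s)-4s}{4s^2}\psi_0 .
\]
By \eqref{eq:dim} and $s\le1/4$, on $(0,1)$ we have
\[
f_z>4\psi_0>0,\qquad f_z+g_z>\frac{(1-4s)(d-2-4s)}{4s^2}\psi_0\ge0 .
\]

To deal with the end points, take
\[
\psi_1=s\bigl(k(k+2)(1-z)+n(n+2)z\bigr)+Ls^2,\qquad c_1=-nk(n+2)(k+2).
\]
The polynomial $\cB\psi_1/s$ equals $-c_1$ at $z=0$ and at $z=1$, so the corresponding $g_z$ is a polynomial. At these two points, $f_z$ does not depend on $L$ and is positive, because $(n+2)(k-2)>0$ and $(n-2)(k+2)>0$. At the same points, $\cB(s^2)/s^2$ equals $(n+2)(n+4)$ and $(k+2)(k+4)$. So $f_z+g_z$ is also positive there for $L$ large. By linearity, the pair $(\psi,c)=(\psi_0+\lambda\psi_1,\lambda c_1)$ has the required properties for small $\lambda>0$. We fix corresponding polynomials $W_1$ and $g$.

\paragraph{Step 3: an exact solution}
We look for
\[
b=b_0+\delta b_1+\hat b,\qquad\mu=1+\delta g+\hat t\,b_0^2,
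\]
with $\hat b$ orthogonal to $1$ and $b_0$ on the sphere, such that the right side of \eqref{eq:radial} equals a constant $\delta c+\hat c$. At $\delta=0$ and $(\hat b,\hat t,\hat c)=0$, the derivative of this equation is
\[
(\hat b,\hat t,\hat c)\mapsto(\Delta_S+2d)\hat b+8d^2\hat t\,sb_0-\hat c .
\]
On invariant functions the kernel of $\Delta_S+2d$ is spanned by $b_0$, and $\int sb_0^2>0$. The derivative is therefore an isomorphism, when $\hat b$ is taken in $C^{j+2,1/2}$ and the values in the invariant functions of class $C^{j,1/2}$ on the sphere. We fix $j$ large. By Step 2 and the implicit function theorem, there is a solution with $(\hat b,\hat t,\hat c)=O(\delta^2)$. The function $b$ is smooth by elliptic regularity and has zero mean. The associated field $u$ satisfies, in $C^1([0,1])$,
\[
|\D u|=\sqrt{nkd}\,\bigl(1+\delta f+O(\delta^2)\bigr),\qquad\mu|\D u|=\sqrt{nkd}\,\bigl(1+\delta(f+g)+O(\delta^2)\bigr).
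\]
For small $\delta>0$, both functions are positive and have positive derivatives. Hence $\mu|\D u|=H(|\D u|)$, where $H$ is smooth, $H>0$ and $H'>0$ on a compact interval of $(0,\infty)$. Extend $H$ to a diffeomorphism of $[0,\infty)$ equal to the identity near $0$ and near infinity, and set $\nu(r)=H(r)/r$. By Step 1, $u$ solves \eqref{eq:stokes}. Since $|\D u|$ is homogeneous of degree zero and not constant, $u$ is not $C^1$.\end{proof}

\appendix
\section{Proofs of the auxiliary lemmas}\label{app}

\paragraph{Proof of Lemma~\ref{lem:gap}}
Write $h=h(\theta)$ and $h'=h(\theta')$. We have $D^2h(\theta):D^2h(\theta')=2\theta\cdot\theta'$ and $\theta'\cdot D^2h(\theta)\theta'=2\theta\cdot\nabla h(\theta')$. Hence the left side of \eqref{eq:gap} equals
\begin{equation}\label{eq:D}
2(1-\theta\cdot\theta')+9h^2-15h'^2+6h'\,\theta\cdot\nabla h(\theta')-6h\,\theta'\cdot\nabla h(\theta)+\bigl(9(\theta\cdot\theta')^2-3\bigr)hh'.
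\end{equation}
Choose orthonormal vectors $e_1,e_2$ and $x,y\ge0$ with $x+y=1$, such that
\[
\theta=\sqrt x\,e_1-\sqrt y\,e_2,\qquad\theta'=\sqrt x\,e_1+\sqrt y\,e_2 .
\]
Then $|\theta'-\theta|^2=4y$. Put $\tau=\sqrt{xy}$ and
\[
h(\xi e_1+\zeta e_2)=A_0\xi^3+A_1\xi^2\zeta+A_2\xi\zeta^2+A_3\zeta^3,\qquad V=xA_0+yA_2,\qquad O=xA_1+yA_3 .
\]
The values $h'$ and $h$ are $\sqrt x\,V\pm\sqrt y\,O$. The values $\theta\cdot\nabla h(\theta')$ and $\theta'\cdot\nabla h(\theta)$ are $\sqrt x(3V-4yA_2)\pm\sqrt y(O-4yA_3)$. Substituting, \eqref{eq:D} becomes $4y(1-Q)$, where
\[
Q=3(1-3\tau^2)O^2+9x^2V^2+12\tau\,(xA_0A_3+xA_1A_2+2yA_2A_3).
\]
We must show that $\sup Q<1$.

Let $\omega=e_1\times e_2$. The squared norm of the restriction of the tensor $D^3h$ to $\omega^\perp$ is
\[
36(A_0^2+A_3^2)+12(A_1^2+A_2^2)=|D^3h|^2-3|D^2h(\omega)|^2+12|\nabla h(\omega)|^2-36h(\omega)^2 .
\]
The first two terms on the right cancel. Schur's inequality for $\omega_1^2,\omega_2^2,\omega_3^2$ reads $4|\nabla h(\omega)|^2\le1+9h(\omega)^2$. Therefore
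\begin{equation}\label{eq:HS}
12A_0^2+4A_1^2+4A_2^2+12A_3^2\le1 .
\end{equation}
Now use
\begin{gather*}
O^2\le xA_1^2+yA_3^2,\qquad V^2\le(x^2+3xy)A_0^2+(y^2+xy/3)A_2^2,\\
2A_0A_3\le A_0^2+A_3^2,\qquad2A_1A_2\le A_1^2+A_2^2,\qquad2A_2A_3\le A_2^2/2+2A_3^2 .
\end{gather*}
This gives $Q\le12k_0A_0^2+4k_1A_1^2+4k_2A_2^2+12k_3A_3^2$, with
\begin{align*}
k_0&=\tfrac34x^3(3-2x)+\tfrac12x\tau,& k_1&=x\bigl(1-\tfrac14(1-3\tau)^2\bigr),\\
k_2&=\tfrac94\tau^4+\tfrac34(x\tau)^2+\tfrac32\tau,& k_3&=\tfrac14(1-3\tau^2)y+\tfrac12\tau+\tfrac32y\tau .
\end{align*}
We have $\tau\le1/2$, $x^3(3-2x)\le1$, and $x\tau,y\tau\le3\sqrt3/16<1/3$. Hence
\[
k_0<\tfrac34+\tfrac16,\qquad k_2<\tfrac9{64}+\tfrac1{12}+\tfrac34<1,\qquad k_3<\tfrac14+\tfrac14+\tfrac12=1 .
\]
Also $k_1<1$, since $x=1$ and $\tau=1/3$ are incompatible. The $k_i$ are continuous on $[0,1]$, so \eqref{eq:HS} concludes the proof.

\paragraph{Proof of Lemma~\ref{lem:ext}}
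Adding \eqref{eq:gap} to the same inequality with $\theta$ and $\theta'$ exchanged shows that $|E(\theta')-E(\theta)|\ge c|\theta'-\theta|$. So the image $\Gamma$ of $E$ is a smooth embedded surface. Inequality \eqref{eq:gap} also implies $df=\Sigma:dE$. For $X$ near $\Gamma$, let $E(\theta)$ be the nearest point of $\Gamma$, and set
\[
F_0(X)=f(\theta)+\Sigma(\theta):(X-E(\theta))+L\,\mathrm{dist}(X,\Gamma)^2 .
\]
Then $\nabla F_0(E(\theta))=\Sigma(\theta)$. By \eqref{eq:gap}, $D^2F_0$ is positive definite on the tangent planes of $\Gamma$. For $L$ large it is therefore positive definite at the points of $\Gamma$. Use this for nearby pairs of points, and \eqref{eq:gap} with continuity for the other pairs. We find a compact neighborhood $\cN$ of $\Gamma$ and $c_1\in(0,1/4)$ such that
\[
G(X)=\max_{Y\in\cN}\bigl(F_0(Y)+\nabla F_0(Y):(X-Y)+c_1|X-Y|^2\bigr)
\]
equals $F_0$ on $\cN$. The function $G-c_1|X|^2$ is convex and Lipschitz.

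Let $\Phi_\lambda(X)=\bigl((1+\lambda^2|X|^2)^{q/2}-1\bigr)/(q\lambda^2)$. For $0<\lambda\le1$, these functions are locally uniformly bounded, and satisfy $D^2\Phi_\lambda\ge I$ and $\Phi_\lambda\ge|X|^2/2$. So there are $C_1$ and $R_1$, independent of $\lambda$, such that $\Phi_\lambda-C_1<G$ on $\cN$ and $\Phi_\lambda-C_1>G$ for $|X|\ge R_1$. Fix $\lambda\le\min(1,\delta/(2R_1))$, and set $G_1=\max(G,\Phi_\lambda-C_1)$.

The function $G_1$ is uniformly convex. It is smooth in the interior of $\cN$ and for $|X|>R_1$. Take a smooth cutoff $\zeta$ supported in this open set, equal to $1$ near $\Gamma$ and for $|X|\ge2R_1$. Set $G_2=\zeta G_1+(1-\zeta)\widetilde G_1$, where $\widetilde G_1$ is a mollification of $G_1$. On the support of $\nabla\zeta$, the mollifications converge in $C^2$. Hence, for a small mollification radius, $G_2$ is smooth and uniformly convex. Since $E$ and $\Sigma$ are equivariant, averaging $G_2$ over $\cO$ preserves $\nabla G_2(E(\theta))=\Sigma(\theta)$. We take $F(X)=\lambda^2G_2(X/\lambda)$.

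\paragraph{Proof of Lemma~\ref{lem:pressure}}
Let $A_0=B_1$ and $A_k=B_{2^k}\setminus B_{2^{k-1}}$ for $k\ge1$. Let $m_k^s$ be the mean of $|\sigma|^s$ on $A_k$, and let $\pi_k=\Delta^{-1}\diver\diver(\sigma1_{A_k})$ be defined by Riesz transforms. By the Calder\'on-Zygmund theorem, $\|\pi_k\|_{L^s(\R^3)}\le C2^{3k/s}m_k$.

Put $c_0=0$. For $k\ge1$, $\pi_k$ is harmonic in $B_{2^{k-1}}$, and we put $c_k=\pi_k(0)$. By equivariance, its Taylor terms of degrees one and two vanish. Interior estimates give $|c_k|\le Cm_k$, and $|\pi_k-c_k|\le C(2^{-k}|x|)^3m_k$ in $B_{2^{k-2}}$. Therefore
\[
\|(\pi_k-c_k)1_{A_i}\|_s\le C\|\sigma1_{A_k}\|_s\times
\begin{cases}2^{-3(1-1/s)(k-i)}&\text{if }i\le k,\\ 2^{-3(i-k)/s}&\text{if }i>k.\end{cases}
\]
By Young's inequality for sequences, $\Pi\sigma=\sum_k(\pi_k-c_k)$ converges in $L^s_w$ and satisfies the stated bound. Finally, a harmonic function in $L^s_w$ grows at most like $|x|^{3/s}$. It is then a polynomial of degree at most two, hence constant if it is equivariant.

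\paragraph{Proof of Lemma~\ref{lem:interp}}
Given $v\in\cX$, cut it off between the radii $R$ and $2R$, and restore the divergence constraint by Bogovskii's operator on this annulus. The correction is bounded in $L^2$ by a constant, independent of $R$, times the $L^2$ norm of $v$ on the annulus. So it tends to zero in $L^2_w$ as $R\to\infty$. Mollifying and averaging over $\cO$ proves the density of $\cD$.

By Korn's inequality and the compactness of $W^{1,q}(B_1)\subset L^q(B_1)$,
\[
\int_{B_1}|v|^q\le\eta\int_{B_1}|\D v|^q+C_\eta\Bigl(\int_{B_1}|v|^2\Bigr)^{q/2}.
\]
Applying this to $v(Rx)/R$, for $R\ge1$, we get
\[
R^{-q}\int_{B_R}|v|^q\le\eta\int_{B_R}|\D v|^q+C_\eta M^{q/2-1}\int_{B_R}|v|^2 .
\]
Multiply by $R^{-6}$, sum over $R=2^k$, $k\ge0$, and rename $\eta$.

\paragraph{Proof of Lemma~\ref{lem:strong}}
We use Fourier-Galerkin approximations, still denoted by $u$; norms are taken in $L^2$ of a cell. The approximate data converge to $u_0$ in $C^\infty$, and the norm of $u(t)$ does not increase. Suppose that $\ell^{-2}\|u\|_{L^\infty}\le1$ on $[-1,t]$. We test the time derivative of the equation with $\partial_tu$, and the equation itself with $-\Delta u$. Using only $D^2F\ge c$, we obtain
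\[
\frac{d}{dt}|\partial_tu|_{L^2}^2\le C|\partial_tu|_{L^2}^2,\qquad|\nabla^2u|_{L^2}\le C\bigl(|\partial_tu|_{L^2}+|u|_{L^2}\bigr).
\]
At $t=-1$ and for large $\ell$, the equation bounds $|\partial_tu|_{L^2}$ by $C(1+|\nabla^2u_0|_{L^2})$, with $C$ depending only on $F$ and $C_0$. This gives \eqref{eq:ut} and a bound in $H^2$, hence a bound in $L^\infty$ independent of $\ell\ge1$. For large $\ell$, the assumption $\ell^{-2}\|u\|_{L^\infty}\le1$ therefore persists up to $t=0$. Testing with $u$ bounds $u$ in $L^\infty_tW^{1,q}$.

Along a subsequence, the gradients of the approximations converge strongly in $L^2$, and the stresses are bounded in $L^{q'}$. The limit is thus a strong solution, the pressure being recovered by Riesz transforms. For two strong solutions $u$ and $\tilde u$, monotonicity of $S$ gives
\[
\frac{d}{dt}|u-\tilde u|_{L^2}^2\le C\bigl(\|u\|_{L^\infty}+\|\tilde u\|_{L^\infty}\bigr)^2|u-\tilde u|_{L^2}^2 .
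\]
Uniqueness, equivariance and continuous dependence follow.

\end{document}
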